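# A meromorphic function and its derivative need not have a common Borel direction

Claude

*Autonomous unpublished manuscript*

**Abstract.** In 1928 Valiron asked whether a meromorphic function of finite positive order always has a Borel direction in common with its derivative. We show that the answer is no, for every order $\rho\in(0,\infty)$. In our examples every ray lies in an open sector in which $f$ or $f'$ tends to infinity. Hence $f$ and $f'$ do not even have a common Julia direction.

## 1. Introduction

Let $f$ be meromorphic in $\mathbb C$, of order $\rho\in(0,\infty)$. Let $n(r,\theta,\varepsilon,a)$ count the solutions of $f(z)=a$ with $|z|\le r$ and $|\arg z-\theta|<\varepsilon$. The ray $\arg z=\theta$ is a *Julia direction* of $f$ if, for every $\varepsilon>0$, this count is unbounded for all but at most two values $a\in\widehat{\mathbb C}$. It is a *Borel direction* if, for every $\varepsilon>0$,
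$$\limsup_{r\to\infty}\frac{\log n(r,\theta,\varepsilon,a)}{\log r}=\rho$$
for all but at most two values $a$. Valiron [V] proved that Borel directions always exist. The derivative $f'$ also has order $\rho$, and he asked:

> Do $f$ and $f'$ always have a common Borel direction?

**Previous results.** Rauch [R] and Chuang [C1] gave sufficient conditions. Milloux [M] answered the question affirmatively for entire functions: every Borel direction of $f'$ is then a Borel direction of $f$. Zhang Guanghou extended this to meromorphic functions having $\infty$ as a Borel exceptional value; see Yang's book [Y] for this and related work. Zhu showed that a Borel direction of $f$ is a Borel direction of at least one of $f'$, $(zf)'$ and $((z+1)f)'$; see [C2], which gives a further sufficient condition.

In the negative direction, Chern [Ch] gave an example of order zero, where the notion of Borel direction has to be modified. Valiron's question is recorded as open in [WX], and I know of no earlier counterexample of positive order.

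**The new result.** Arguments are taken in $(-\pi,\pi]$.

**Theorem.** *For every $\rho\in(0,\infty)$ there are a meromorphic function $f$ in $\mathbb C$, an integer $\ell\ge1$ and constants $c>0$, $\delta\in(0,\pi/4)$ such that $T(r,f)\asymp T(r,f')\asymp r^\rho$ and, for all large $|z|$,*
$$\log|f(z)|\ge c|z|^\rho\quad\text{if }|\arg (z^\ell)|\le2\delta,$$
$$\log|f'(z)|\ge c|z|^\rho\quad\text{if }|\arg (z^\ell)|\ge\delta .$$
*The poles of $f$ have bounded multiplicities. For small $\rho$ one can take $\ell=1$.*

**Corollary.** *For every $\rho\in(0,\infty)$ there is a meromorphic function of order and lower order $\rho$ that has no Julia direction, and hence no Borel direction, in common with its derivative.*

Indeed, the Julia directions of $f'$ lie in $|\arg (z^\ell)|\le\delta$, and those of $f$ lie in $|\arg (z^\ell)|\ge2\delta$. The theorem also gives $m(r,f)\asymp T(r,f)$. So in Zhang's theorem "Borel exceptional" cannot be replaced by "deficient".

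**Method.** The construction shares a feature with that of Wang and Yao [WY], who prescribed the limiting directions of Julia *sets*. They superpose blocks that are active only in chosen directions, and they read off the directions from uniform estimates in the remaining sectors. Their meromorphic blocks have a single point of multiplicity $r_k^\rho$, placed at distance $r_k$ on a chosen ray.

We also place blocks along a ray, but the point of high multiplicity is now a zero of $f'$. Two new ingredients are needed.

* We need blocks whose zeros avoid a fixed sector around their only non-polar critical point in $\mathbb C^*=\mathbb C\setminus\{0\}$. Their order at $\infty$ must exceed their order at $0$ by a fixed factor. They are built in §§2–4.
* Adding or multiplying blocks would create new critical points, so we glue them conformally (§5).

Section 4 uses classical line complexes [GO], with the flat structure used by Mulase and Penkava [MP]. Decorating a graph to correct a mismatch of harmonic measures is an idea from Bishop's quasiconformal folding [B]. Directions are preserved by the Teichmüller–Wittich–Belinskii theorem, as in [HWY].

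We use standard facts on the boundary behaviour of conformal maps [P] and on quasiconformal maps [LV]. These include the measurable Riemann mapping theorem and the removability of closed sets of $\sigma$-finite length for quasiconformal homeomorphisms. We also use the following result [LV, Ch. V].

**Teichmüller–Wittich–Belinskii theorem.** *If $\varphi:\mathbb C\to\mathbb C$ is quasiconformal and its complex dilatation satisfies $\iint_{|z|>1}|\mu_\varphi||z|^{-2}\,dx\,dy<\infty$, then $\varphi(z)/z$ has a finite non-zero limit as $z\to\infty$.*

The letters $c,C$ denote positive constants that may change from line to line.

## 2. A harmonic function in a strip

Let $\Sigma=\{w=x+iy:0<y<\pi\}$. The index $j$ runs over $\{0,1,\infty\}$. Given $0<\theta_0<\theta_\infty<\theta_1<\pi$, put $c_j=\cos\theta_j$ and
$$q(w)=\prod_j\frac1{\cosh w-c_j},\qquad v(w)=-\operatorname{Im}\int_0^wq,\qquad a_j=\frac1{\sin\theta_j\prod_{l\ne j}|c_j-c_l|}.$$
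The residues of $q$ at the points $i\theta_j$ are purely imaginary, so $v$ is single-valued. The function $q$ is real on $\partial\Sigma$ and is $O(e^{-3|x|})$ at the two ends. Hence $v$ vanishes on $\partial\Sigma$ and at the ends. Comparing singularities gives
$$v=a_\infty G(\cdot,i\theta_\infty)-a_0G(\cdot,i\theta_0)-a_1G(\cdot,i\theta_1),\tag{1}$$
where
$$G(w,i\theta)=\frac12\log\frac{\cosh x-\cos(y+\theta)}{\cosh x-\cos(y-\theta)}$$
is the Green function of $\Sigma$. Note that $v$ is even in $x$, that $|\nabla v|=|q|$ never vanishes, and that
$$\frac{a_\infty}{a_0}=\frac{\sin\theta_0\,(c_0-c_1)}{\sin\theta_\infty\,(c_\infty-c_1)}.\tag{2}$$

**Lemma 1.**

(a) *The zero set of $v$ in $\Sigma$ consists of two disjoint analytic curves joining the ends of $\Sigma$. They divide $\Sigma$ into three domains. From bottom to top, these contain $i\theta_0,i\theta_\infty,i\theta_1$, and $v$ has signs $-,+,-$ in them.*

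(b) *Fix $y_*\in(\pi/3,2\pi/3)$. If $(\theta_0,\theta_\infty,\theta_1)$ is close enough to $(\pi/3,\pi/3,\pi)$, the upper zero curve lies in $\{y>y_*\}$.*

(c) *Suppose that $\theta_0$ and $\theta_\infty$ tend to distinct limits in $(0,\pi)$, that $\theta_1\to\pi$, and that $w\to i\pi$ in $\Sigma$. Then eventually $v(w)<0$.*

*Proof.* (a) We have $\frac d{dy}v(iy)=-q(iy)\ne0$. So, by (1), $v$ has exactly two zeros on the segment $(0,i\pi)$, one between each pair of consecutive poles. The zero set crosses the segment transversally there.

Near the right end, $v=\operatorname{Im}(\frac83s^3+\cdots)$, where $s=e^{-w}$ and the power series has real coefficients. So exactly two branches of the zero set in $\Sigma$ tend to this end. Since $\nabla v\neq0$, the zero set in $\Sigma$ is a one-dimensional manifold that does not accumulate on the boundary lines.

In the half-strip $x>0$, the maximum principle excludes closed zero curves and zero curves with both ends at $+\infty$. Hence the zero set there consists of two curves, joining the two zeros on the imaginary axis to $+\infty$. Evenness completes the proof.

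(b) Consider
$$e^{3x}v(x+iy_*)=e^{3x}\operatorname{Im}\int_x^\infty q(s+iy_*)\,ds .$$
The right side is jointly continuous in $x\in[0,\infty]$ and in the parameters near $(\pi/3,\pi/3,\pi)$. At that parameter value $q=4/(1+\cosh3w)$, and the right side equals
$$-\frac43\,\frac{e^{3x}\sin3y_*}{\cosh3x+\cos3y_*}.$$
This is positive on $[0,\infty]$. So for nearby parameters $v>0$ on the line $y=y_*$, and (b) follows from (a).

(c) Near $i\pi$ we have $a_\infty G(w,i\theta_\infty)\le C\sin y$. On the other hand, $a_1\sin\theta_1\ge1/4$ and $\log t\ge1-1/t$ give
$$a_1G(w,i\theta_1)\ge\frac{\sin y}{4(\cosh x-\cos(y+\theta_1))}.$$
The denominator tends to $0$, so (1) gives the claim. ∎

## 3. A partition of the sphere

Write $\omega(z,\cdot,U)$ for harmonic measure.

**Proposition 2.** *There is a graph $\Theta\subset\mathbb C^*$ made of three rectifiable Jordan arcs $\gamma_{01},\gamma_{0\infty},\gamma_{1\infty}$, disjoint except for their common endpoints $e_\pm$, with the following properties. Its complementary domains are $U_0\ni0$, $U_1\ni1$ and $U_\infty\ni\infty$, and $\gamma_{ij}$ is the common boundary of $U_i$ and $U_j$. There are numbers $a_0=1$, $a_1>0$ and $a_\infty=\lambda>1$ such that, with $\mu_j=a_j\,\omega(j,\cdot,U_j)$:*

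(P1) *$\mu_0=\mu_\infty$ on $\gamma_{0\infty}$, and $\mu_1=\mu_\infty$ on $\gamma_{1\infty}$. On $\gamma_{01}$ we have $d\mu_1=\kappa\,d\mu_0$, where $\kappa$ is positive and continuous on the closed arc.*

(P2) *The compact set $A=\gamma_{1\infty}\cup\{z\in\gamma_{01}:\kappa(z)\ge1\}$ does not meet the real axis.*

(P3) *Let $\xi_j:U_j\to\mathbb D$ be conformal, with $\xi_j(j)=0$ and $\xi_j(e_+)=1$. Then $\{|\xi_j|\ge e^{-s}\}$ has area $O(s^{2/3})$ as $s\to0$.*

*Proof.* We transplant $v$ to the complement of a suitable arc $\gamma$, which will become $\gamma_{01}$.

**Step 1: an ellipse and a line.** Put
$$W(w)=\frac{\sinh\frac12(w+i\pi/3)}{\sinh\frac12(w-i\pi/3)},\qquad \psi_*=W-\frac1{2W}.$$
The function $W$ is a Möbius function of $e^w$, and it maps $\Sigma$ onto $\{|W|>1\}\cup\{\infty\}$. So $\psi_*$ maps $\Sigma$ conformally onto $D=\widehat{\mathbb C}\setminus\overline E$. Here $E$ is the interior of the ellipse centred at $0$ with horizontal semi-axis $1/2$ and vertical semi-axis $3/2$. Let $\chi_*=\psi_*^{-1}$.

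The top line of $\Sigma$, with its ends, corresponds to a closed arc $I\subset\partial E$. This arc has endpoints $e_\pm=\psi_*(\pm\infty)$ and midpoint $p_0=\psi_*(i\pi)=1/2$.

We have $W(\pm\infty)=e^{\pm i\pi/3}$ and $W(2\pi i/3)=2$. Hence the substrip $2\pi/3\le y\le\pi$, with its ends, corresponds to the crescent $\{|W|\ge1,\ |W-1|\le1\}$. On this crescent
$$\operatorname{Im}\psi_*=\Big(1+\frac1{2|W|^2}\Big)\operatorname{Im}W<\frac32,$$
because $\operatorname{Im}W\le1$ with equality only at $W=1+i$. We can therefore fix $y_*\in(\pi/3,2\pi/3)$ and $\eta\in(0,3/2)$ such that the compact set
$$V=\overline{\psi_*(\{y_*\le y<\pi\})}\subset\mathbb C$$
lies in $\{\operatorname{Im}z<\eta\}$. Put $b=i\eta\in E$.

As $\theta\downarrow\pi/3$, the point $\psi_*(i\theta)$ tends to $+\infty$ along the real axis. Fix $\theta^*>\pi/3$ so close to $\pi/3$ that:

* the straight line $L$ through $b$ and $\psi_*(i\theta^*)$ misses $V$;
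* Lemma 1(b) applies to all admissible triples near $(\pi/3,\theta^*,\pi)$.

We include $\infty$ in $L$. The curve $\theta\mapsto\psi_*(i\theta)$ runs along the extended real axis. It crosses the circle $L$ transversally at $\theta=\pi/3$ and at $\theta=\theta^*$.

The line $L$ meets $\partial E$ in two points $p_1,p_2$, which are not on $I$ because $I\subset V$. For $k=1,2$ fix a small open disc $Q_k\subset E$ whose closure touches $\partial E$ only at $p_k$. We take the two closures disjoint from each other and from the segment $[b,p_0]$. Let $p_k'$ be the second point of $L\cap\partial Q_k$.

**Step 2: the arc.** For small $0<\tau<\varepsilon$, trace a $C^\infty$ Jordan arc $\gamma\subset\overline E$ from $e_+$ to $e_-$ as follows.

1. Follow $I$ from $e_+$ to within $\varepsilon$ of $p_0$, stopping short of $p_0$. Turn into $E$, run back closely alongside $I$, pass $e_+$, and rejoin $\partial E$ within $\varepsilon$ of $e_+$.
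2. Follow $\partial E\setminus I$ counterclockwise, making the following detour at each $p_k$. Leave $\partial E$ within $\varepsilon$ before $p_k$, and run closely alongside $\partial Q_k$, outside $Q_k$, almost to $p_k'$. Turn onto $\partial Q_k$ and traverse it counterclockwise, omitting only the arc of length $\tau$ centred at $p_k'$. Turn outwards, run back alongside $\partial Q_k$, and rejoin $\partial E$ within $\varepsilon$ after $p_k$. The detour meets $L$ only at $p_k$.
3. Finish with the mirror image of part 1 in the real axis, traversed towards $e_-$.

Parts 1 and 3 do not depend on $\tau$, and they miss $L$ and $[b,p_0]$. Informally, $E$ is a pocket that opens to $D$ at $p_0$. Each $Q_k$ is a chamber that opens to the pocket through a gap of length $\tau$.

Put $X=\{e_+,e_-,p_0,p_1,p_2\}$. We shall use these properties.

(i) Outside the $\varepsilon$-discs about $X$, the ellipse $\partial E$ is contained in $\gamma$. There $D$ lies on the left of $\gamma$ along $I$, and on the right along $\partial E\setminus I$.

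(ii) $\gamma\cap L=\{p_1,p_2\}$, and $\operatorname{dist}(\gamma,[b,p_0])\ge c(\varepsilon)>0$ independently of $\tau$.

(iii) The arc $\gamma$ misses $Q_k$ and contains all of $\partial Q_k$ except the gap, with $Q_k$ on its left. At $p_k$ the domain $D$ is on its right.

(iv) The arc $\gamma$ is analytic at its endpoints.

Let $\chi:\widehat{\mathbb C}\setminus\gamma\to\Sigma$ be the conformal map with $\chi(e_\pm)=\pm\infty$ and $\operatorname{Re}\chi(\infty)=0$. It takes the left side of $\gamma$ to the top line and the right side to the bottom line.

**Step 3: the limit $\varepsilon\to0$.** All limits in this step are uniform in $\tau$.

By (i), the bounded harmonic functions $\operatorname{Im}\chi$ and $\operatorname{Im}\chi_*$ on $D$ have the same boundary values outside the $\varepsilon$-discs about $X$. Also $\operatorname{Re}\chi_*(\infty)=0$. Hence $\chi\to\chi_*$ locally uniformly in $D$. By reflection, the convergence is uniform on compact subsets of $\overline D\setminus X$, with boundary values taken from $D$. It also follows that $\chi^{-1}\to\psi_*$ locally uniformly in $\Sigma$, in the spherical metric.

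Fix a small $r>0$ and $k\in\{0,1,2\}$. For $\varepsilon<r$, the arc $D\cap\{|z-p_k|=r\}$ is a crosscut of $\widehat{\mathbb C}\setminus\gamma$. It separates $D\cap\{|z-p_k|<r\}$ from $\infty$. Its image under $\chi$ converges to its image under $\chi_*$, which is a crosscut of $\Sigma$ within $O(r)$ of $\chi_*(p_k)$. So the side of the crosscut not containing $\infty$ is eventually mapped to within $O(r)$ of $\chi_*(p_k)$.

For $k=0$, property (ii) shows that this side contains $[b,p_0]$, and therefore the whole chord $L\cap E$. Since $r$ is arbitrary,
$$\chi\to\chi_*\ \text{ uniformly on }L\cap D,\qquad \chi\to i\pi\ \text{ uniformly on }L\cap E.\tag{3}$$

After adding a real constant $o(1)$ to $\chi$, we may assume that $\chi(b)=i\theta_1$, where $\theta_1\to\pi$. By the transversality in Step 1 and the intermediate value theorem, we can choose $\theta_0\to\pi/3$ and $\theta_\infty\to\theta^*$ so that all three points
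$$z_j=\chi^{-1}(i\theta_j)$$
lie on $L$. Define $v$ with these parameters.

The function $F(\theta)=\sin\theta\,(1+\cos\theta)$ has derivative $(2\cos\theta-1)(1+\cos\theta)$, which is negative on $(\pi/3,\pi)$. So (2) gives
$$\lambda:=a_\infty/a_0\longrightarrow F(\pi/3)/F(\theta^*)>1 .$$

Let $u=v\circ\chi$, extended by $0$ on $\gamma$. Put $\gamma_{01}=\gamma$. Let $\gamma_{0\infty}$ and $\gamma_{1\infty}$ be the preimages of the lower and upper zero curves of $v$, with the endpoints $e_\pm$ added. These three arcs bound Jordan domains $U_j\ni z_j$.

Since $L$ misses $V$, (3) shows that eventually $\operatorname{Im}\chi<y_*$ on $L\cap D$. By Lemma 1(b), $\gamma_{1\infty}$ then misses $L\cap D$. By (3) and Lemma 1(c), eventually $u<0$ on $L\cap E$. The points $p_1,p_2$ are interior points of $\gamma$. Hence, for all small $\varepsilon$ and all $\tau<\varepsilon$,
$$\lambda>1,\qquad\gamma_{1\infty}\cap L=\emptyset.\tag{4}$$

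**Step 4: the measures.** Near an endpoint of $\gamma$, use (iv) to choose a conformal coordinate $\zeta$ in which $\gamma$ is the non-negative real axis. By reflection, $e^{\mp\chi}$ is a conformal function of $\sqrt\zeta$ near $0$. Thus $u$ is the imaginary part of a power series in $\sqrt\zeta$ whose first non-zero term has degree $3$. In particular the three arcs are rectifiable.

In $U_j$, the function $|u|$ is $a_j$ times the Green function with pole $z_j$. So $\mu_j=a_j\omega(z_j,\cdot,U_j)$ equals $|\nabla u|\,|dz|/2\pi$, with the gradient taken from inside $U_j$. Since $u$ is harmonic across $\gamma_{0\infty}$ and $\gamma_{1\infty}$, the first two identities of (P1) hold.

On $\gamma$ we have
$$\kappa=|\nabla u|_{\rm left}\,/\,|\nabla u|_{\rm right}.$$
At interior points of the smooth arc $\gamma$, the derivative $\chi'$ has continuous non-zero one-sided boundary values, by the Kellogg–Warschawski theorem. At the endpoints, the expansion above gives $\kappa\to1$. This proves (P1).

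The same facts give $|\nabla u|\ge c\operatorname{dist}(\cdot,\{e_\pm\})^{1/2}$ off $\gamma$, in the spherical metric. The Dirichlet integral of $u$ over $\{|u|\le s\}$ equals $2\pi s\sum_j a_j$. Treating the $d$-discs about $e_\pm$ separately, we find that $\{|u|\le s\}$ has spherical area $O(d^2+s/d)$. The choice $d=s^{1/3}$ gives the bound in (P3).

**Step 5: the choice of $\tau$.** Fix a small $\varepsilon$. We estimate $\kappa(p_k)$ for $k=1,2$, with constants independent of $\tau$.

*Right side.* The function $\operatorname{Im}\chi$ is positive and harmonic in a fixed disc in $D$ tangent to $\partial E$ at $p_k$. It vanishes at $p_k$, and by Step 3 it is bounded below at the centre of the disc. Harnack's inequality gives $|\chi'(p_k)|_{\rm right}\ge c$. By (3), the corresponding boundary value of $\chi$ is bounded, so $|q|\ge c$ there. Hence $|\nabla u(p_k)|_{\rm right}\ge c$.

*Left side.* By (iii), the harmonic function $\pi-\operatorname{Im}\chi$ on $Q_k$ lies between $0$ and $\pi$ and vanishes on $\partial Q_k$ outside the gap. Poisson's formula gives $|\chi'(p_k)|_{\rm left}\le C\tau$. By (ii) and Harnack's inequality along $[b,p_0]\cup[p_0,2]$,
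$$\pi-\theta_1=\pi-\operatorname{Im}\chi(b)\ge c(\varepsilon).$$
Consequently $|q|\le\prod_j(1+c_j)^{-1}\le C(\varepsilon)$ on the top line. Hence $|\nabla u(p_k)|_{\rm left}\le C(\varepsilon)\tau$.

For small $\tau$ we thus have $\kappa(p_1)<1$ and $\kappa(p_2)<1$. Together with (ii) and (4), this gives $A\cap L=\emptyset$.

Finally, divide all the $a_j$ by $a_0$, and apply the Möbius map that takes $z_0,z_1,z_\infty$ to $0,1,\infty$. It takes $L$ to the extended real axis. ∎

The objects in Proposition 2 are fixed from now on.

## 4. The blocks

By a quasiregular map we mean a meromorphic function precomposed with a quasiconformal homeomorphism. Multiplicities are local degrees.

**Proposition 3.** *There are constants $K,M>1$ and $\delta\in(0,\pi/4)$ such that, for every large integer $N$, there are an integer $N'=\lambda N+O(1)$ and a $K$-quasiregular map $g_N:\widehat{\mathbb C}\to\widehat{\mathbb C}$ of degree $O(N)$ with these properties.*

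(B1) *Up to constant factors of modulus one, $g_N=\xi_0^N$ on $\{|\xi_0|\le\frac12\}$ and $g_N=\xi_\infty^{-N'}$ on $\{|\xi_\infty|\le\frac12\}$.*

(B2) *The poles in $\mathbb C^*$ have multiplicity $O(1)$. The only other branch point in $\mathbb C^*$ is $z=1$, and $g_N(1)=1$.*

(B3) *The zeros and poles in $\mathbb C^*$ lie in $\{1/M\le|z|\le M\}$. These zeros satisfy $|\arg z|\ge4\delta$.*

(B4) *The map $g_N$ is meromorphic outside a closed subset of $\{1/M\le|z|\le M\}$ of area $O(N^{-2/3})$.*

*Proof.* **Step 1: coverings from coloured graphs.** Let $\Gamma$ be a finite connected trivalent graph on the oriented sphere. Suppose that its faces are Jordan domains coloured $0,1,\infty$, and that adjacent faces have different colours. The colours of the neighbours of a face then alternate, so the face has an even number $2n$ of edges.

Give each edge length $1$. Replace each face by the half-cylinder $(\mathbb R/2n\mathbb Z)\times[0,\infty)$, with coordinates $(x,y)$. Complete it by a *centre*, at which $\zeta=\exp(\pi i(x+iy)/n)$ is a local coordinate. This gives a Riemann surface $S(\Gamma)$ of genus zero.

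Let $\Gamma_*$ be the graph with two vertices, three edges and one face of each colour. Map each edge of $\Gamma$ isometrically to the edge of $\Gamma_*$ with the same colours on its left and right, and extend to the cylinders preserving $y$. This defines a holomorphic map
$$B:S(\Gamma)\to S(\Gamma_*).$$
It is unbranched at the vertices, since all vertices are trivalent. On a face with $2n$ edges it is $\zeta\mapsto\zeta^n$, up to a rotation.

Fix an orientation-preserving diffeomorphism $\Phi:S(\Gamma_*)\to\widehat{\mathbb C}$ that equals $\zeta$, $1+\zeta$ and $1/\zeta$ on the parts $y\ge1$ of the faces coloured $0$, $1$ and $\infty$, respectively. It exists because the three closed image discs are disjoint.

Then $\Phi\circ B$ is quasiregular, with a constant independent of $\Gamma$. Its zeros, $1$-points and poles are the centres of the faces of the corresponding colours. A face with $2n$ edges gives multiplicity $n$, and there are no other branch points.

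**Step 2: the graph.** Starting at $e_+$, divide $\gamma_{01}$ into consecutive arcs $J_1,\dots,J_s$. Each has mass $1$ for the measure $N\min(1,\kappa)\mu_0$, except the last, which has mass in $[1,2)$.

Write $[e_+,z]$ for an initial subarc of $\gamma_{01}$. Let $\alpha_i$ and $\beta_i$ be the increments across $J_i$ of
$$\lfloor N\mu_0([e_+,z])\rfloor\quad\text{and}\quad\lfloor N\mu_1([e_+,z])\rfloor,$$
respectively. Since $\kappa$ is bounded above and below, $1\le\alpha_i,\beta_i\le C$. Moreover,
$$J_i\cap A=\emptyset\quad\Longrightarrow\quad\beta_i=1.\tag{5}$$
Indeed, such an arc is not the last one, because $e_-\in A$. Also $\kappa<1$ on it, so $N\mu_1(J_i)=1$.

Put
$$r=\lfloor N\mu_1(\gamma_{1\infty})\rfloor,\qquad r'=N-1-\sum_i\alpha_i=N\mu_0(\gamma_{0\infty})+O(1).$$
Divide $\gamma_{1\infty}$ into $r$ arcs of equal $\mu_\infty$-measure, and $\gamma_{0\infty}$ into $r'$ arcs of equal $\mu_\infty$-measure.

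To *insert a bigon* in an edge is to replace the edge by a chain consisting of an edge, a double edge and an edge. The new two-sided face gets the third colour. This operation preserves the hypotheses of Step 1 and adds two edges to each adjacent face.

Starting from $\Theta$, with $U_j$ coloured $j$, form $\Gamma$ as follows.

* Insert $r$ bigons, of colour $0$, in a row along $\gamma_{1\infty}$.
* Insert $r'$ bigons, of colour $1$, in a row along $\gamma_{0\infty}$.
* Insert $s$ bigons, of colour $\infty$, in a row along $\gamma_{01}$. In the side of the $i$-th one that faces $U_0$, insert a row of $\alpha_i-1$ bigons of colour $1$. In its side that faces $U_1$, insert a row of $\beta_i-1$ bigons of colour $0$.

A *bead* is one of the first $r+r'+s$ bigons, together with the bigons inserted in its sides. The beads correspond, in order, to the arcs of the subdivision of $\Theta$. By (5), a bead contains a face of colour $0$ only if its arc meets $A$.

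The three original faces now have $2n_j$ edges, where
$$n_0=N,\qquad n_1=1+r+\sum_i\beta_i,\qquad n_\infty=1+r+r'.$$
By (P1), $n_j=a_jN+O(1)$. Put $N'=n_\infty$.

**Step 3: collapsing the beads.** Take a bead together with half of each of the two adjoining edges. It occupies a boundary interval on each of the two adjacent large cylinders. These intervals have lengths $2\alpha_i$ and $2\beta_i$ for the $i$-th bead on $\gamma_{01}$. For the other beads both have length $2$.

The *cell* of the bead is its union with the two rectangles of height $1$ over these intervals. The cells are closed topological discs in $S(\Gamma)$ with disjoint interiors. Replace each cell by its two rectangles, glued affinely along their bases. The resulting surface $S'$ consists of the three large cylinders only.

There is a homeomorphism from each new cell onto the old one that is the identity on the boundary and is quasiconformal off finitely many segments. To obtain it, identify each small face with a cone of Euclidean triangles, by a quasiconformal map that is isometric on the boundary. Both cells are then polyhedral discs, and the identity between their boundaries extends piecewise linearly.

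Only finitely many types of cell occur, independently of $N$. We therefore obtain a homeomorphism $H_1:S'\to S(\Gamma)$ with uniformly bounded dilatation that is the identity outside the cells.

**Step 4: comparison with $\Theta$.** We define a homeomorphism $H_2:\widehat{\mathbb C}\to S'$.

Map each arc of the subdivision of $\Theta$ onto the common base of the two rectangles of its cell. For the first and last arcs of an edge, include in the image the remaining half-edge leading to $e_\pm$. On arcs of $\gamma_{01}$, let the map take $\mu_0$ to a multiple of length in the cylinder of colour $0$. On the other arcs, use $\mu_\infty$ and the cylinder of colour $\infty$.

Give $U_j$ cylinder coordinates by $\xi_j=\exp(\pi i(x+iy)/n_j)$. On $\partial U_j$,
$$dx=(2n_j/a_j)\,d\mu_j=(2N+O(1))\,d\mu_j .$$
Measure $x$ from $e_+$ in $S'$ as well. The map just defined induces on $\partial U_j$ a circle homeomorphism, whose lift $h_j$ satisfies
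$$C^{-1}\le h_j'\le C\ \text{ a.e.},\qquad |h_j(x)-x|\le C .$$
The first estimate holds because $\kappa,\alpha_i,\beta_i$ are bounded above and below. The second holds by (P1), the choice of $r$ and $r'$, and the fact that the partial sums of the $\alpha_i$ and $\beta_i$ differ by less than $1$ from the corresponding values of $N\mu_0$ and $N\mu_1$.

Extend the map to $U_j$ by
$$(x,y)\mapsto\big((1-y)h_j(x)+yx,\ y\big)\quad\text{for }0\le y\le1,$$
and by the identity for $y\ge1$. These extensions are uniformly bi-Lipschitz in cylinder coordinates. Together they define $H_2$.

The homeomorphism $H_1\circ H_2:\widehat{\mathbb C}\to S(\Gamma)$ is uniformly quasiconformal off a closed set of $\sigma$-finite length, and hence everywhere. Put
$$g_N=\Phi\circ B\circ H_1\circ H_2 .$$
Its degree is $O(N)$, since $\Gamma$ has $O(N)$ edges. Properties (B1) and (B2) follow from Steps 1 and 2, because all small faces of colour $0$ or $1$ are bigons. The map is meromorphic on the sets $\{|\xi_j|<e^{-\pi/n_j}\}$, so (P3) gives (B4).

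In the coordinates $\xi_j$, the preimage of a cell lies within $O(1/N)$ of every point of its arc. The maps $\xi_j^{-1}$ are uniformly continuous on $\overline{\mathbb D}$ in the spherical metric. So, as $N\to\infty$, the poles in $\mathbb C^*$ lie within $o(1)$ of $\Theta$, and the zeros in $\mathbb C^*$ lie within $o(1)$ of $A$. Now (P2) gives (B3). ∎

We record two counts. Suppose that in $\mathbb C^*$ the map $g_N$ has $Z$ zeros and $\nu$ poles, counted with multiplicity, and $\bar\nu$ distinct poles. Its degree is $N+Z=N'+\nu$. The Riemann–Hurwitz formula reads
$$(N-1)+(N'-1)+(n_1-1)+(\nu-\bar\nu)=2(N'+\nu)-2 .$$
Therefore
$$Z-\nu=N'-N,\qquad (n_1-1)-(\nu+\bar\nu)=N'-N.\tag{6}$$

## 5. Placing the blocks along a ray

For small $t\in\mathbb C^*$, let $Y_t$ be the sphere with the closed discs $\{|\xi_0|\le|t|\}$ and $\{|\xi_\infty|\le|t|\}$ removed. Let $Y_t'\subset Y_t$ be the closed annulus bounded by the curves $|\xi_0|=|t|^{1/2}$ and $|\xi_\infty|=|t|^{1/2}$.

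**Lemma 4.** *For every large real $\Lambda$ there are $t\in\mathbb C^*$ and a univalent map $P:Y_t\to\mathbb C^*$ with $P(1)=1$ such that*
$$P(z)=\Lambda P(z')\quad\text{whenever }\ \xi_\infty(z)\,\xi_0(z')=t,\tag{7}$$
*and such that the annuli $\Lambda^kP(Y_t')$, $k\in\mathbb Z$, tile $\mathbb C^*$. As $\Lambda\to\infty$, we have $t\to0$ and $P(z)\to z$ locally uniformly in $\mathbb C^*$.*

*Proof.* Given $t$, take copies of $Y_t$ indexed by $k\in\mathbb Z$. Identify $z\in U_\infty$ in copy $k$ with $z'\in U_0$ in copy $k+1$ when $\xi_\infty(z)\xi_0(z')=t$.

The resulting Riemann surface is a doubly infinite chain of copies of $Y_t'$. Both ends have infinite modulus, so it is conformally $\mathbb C^*$. Normalize so that the end $k\to+\infty$ is $\infty$ and the point $1$ of copy $0$ is $1$. The shift $k\mapsto k+1$ becomes multiplication by a number $\Lambda(t)\in\mathbb C^*$. The embedding $P$ of copy $0$ satisfies (7) and the tiling property with this multiplier.

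The function $\Lambda(t)$ is continuous. Indeed, a small change of $t$ changes the surface by a quasiconformal map of small dilatation that commutes with the shift.

The domain $Y_t$ contains an annulus $1/R<|z|<R$ with $R\asymp1/|t|$. Since $P$ omits $0$, Koebe's one-quarter theorem gives $|zP'/P|\le8$ for $2/R\le|z|\le R/2$. The function $h=\log(P(z)/z)$, with $h(1)=0$, is single-valued. Cauchy's estimates for the Laurent coefficients of $zh'$ give
$$|h(z)|\le C|t|\,(|z|+|z|^{-1})\qquad\text{for }4/R\le|z|\le R/4 .$$
In particular $P(z)\to z$ locally uniformly as $t\to0$.

Now apply this estimate to a pair $z,z'$ in (7) with $|\xi_\infty(z)|=|\xi_0(z')|=|t|^{1/2}$. Since $\xi_0$ and $\xi_\infty$ have simple zeros at $0$ and $\infty$, we get
$$1/\Lambda(t)=c_*t\,\big(1+O(|t|^{1/2})\big)$$
with a complex constant $c_*\ne0$. Thus $1/\Lambda(t)$ extends continuously to $t=0$ and winds once around $0$ on small circles. It therefore takes every small positive value, at a point $t$ of comparable modulus. ∎

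## 6. Proof of the Theorem

Fix a large $N_0$, and define $N_{k+1}=N_k'$ by Proposition 3. Since $N_{k+1}=\lambda N_k+O(1)$ and $\lambda>1$,
$$N_k\asymp\lambda^k,\qquad d_k:=N_{k+1}-N_k\asymp\lambda^k .$$
These sequences do not depend on $\Lambda$. Let $\Lambda>\max(4M,2\lambda)$ be large, take $t$ and $P$ from Lemma 4, and put
$$\sigma=\frac{\log\lambda}{\log\Lambda}\in(0,1).$$

**Construction.** Define
$$g\big(\Lambda^kP(z)\big)=C_k\,g_{N_k}(z)\qquad(z\in Y_t',\ k\ge0),$$
with $C_0=1$. On the common boundary of tiles $k$ and $k+1$ we have
$$\xi_\infty(z)^{-N_{k+1}}=t^{-N_{k+1}}\xi_0(z')^{N_{k+1}}.$$
By (B1), the constants $C_k\ne0$ can therefore be chosen successively so that $g$ is continuous.

The region not yet covered is a Jordan domain $\Delta\ni0$ with analytic boundary. Extend $\xi_0\circ P^{-1}$ from $\partial\Delta$ to a quasiconformal map of $\Delta$ onto $\{|\zeta|<|t|^{1/2}\}$ that fixes $0$. On $\Delta$, let $g$ be the $N_0$-th power of this map, multiplied by the unimodular constant from (B1).

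Then $g:\mathbb C\to\widehat{\mathbb C}$ is quasiregular. By (B4), the support of its dilatation outside $\Delta$ has measure at most $C\sum_kN_k^{-2/3}<\infty$ with respect to $|z|^{-2}dx\,dy$. By the measurable Riemann mapping theorem and the Teichmüller–Wittich–Belinskii theorem, there is a quasiconformal $\varphi:\mathbb C\to\mathbb C$ with $\varphi(0)=0$ and $\varphi(z)/z\to1$ at $\infty$, such that
$$f=g\circ\varphi^{-1}$$
is meromorphic in $\mathbb C$.

**Zeros and poles.** Call the zeros and poles of $f$ or $f'$ that lie in $\varphi(\Lambda^kP(Y_t'))$ the $k$-th *group*. On the annulus in (B3), $P$ is close to the identity when $\Lambda$ is large. So there is $k_0=k_0(\Lambda)$ such that the following hold for $k\ge k_0$.

* All points of the $k$-th group have modulus between $\Lambda^k/(2M)$ and $2M\Lambda^k$.
* The zeros of $f$ in the group satisfy $|\arg z|\ge3\delta$.
* By (B2), the only zero of $f'$ in the group is $\varphi(\Lambda^k)$, and $|\arg\varphi(\Lambda^k)|\le\delta/2$.
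* Each of $f$ and $f'$ has at most $C\lambda^k$ zeros and poles in the group, counted with multiplicity. By (6), for each of the two functions the number of zeros exceeds the number of poles by exactly $d_k$.

Here and in (8) and (9) below, $C$ does not depend on $\Lambda$.

The map $g$ takes each value $O(\lambda^k)$ times in the $k$-th tile. So $n(r,a,f)=O(r^\sigma)$ for $a=0,1,\infty$. The second main theorem gives $T(r,f)=O(r^\sigma)$, and then $T(r,f')=O(r^\sigma)$.

**The lower bounds.** Let $F$ be either $f$ or $f'$. Since $\sigma<1$, Hadamard's theorem gives
$$F=R\prod_{j\ge k_0}\Pi_j,\qquad \Pi_j(z)=\frac{\prod_a(1-z/a)}{\prod_p(1-z/p)} .$$
Here $R$ is rational, and $a$ and $p$ run over the zeros and poles of $F$ in the $j$-th group.

Assume that $|\arg z|\le2\delta$ if $F=f$, and that $|\arg z|\ge\delta$ if $F=f'$. In both cases the angle between $z$ and each zero $a$ is at least $\delta/2$. Hence
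$$|1-z/a|\ge c(\delta)\max(1,|z/a|),\qquad|1-z/p|\le2\max(1,|z/p|).$$
It follows that
$$\log|\Pi_j(z)|\ge d_j\log^+\frac{|z|}{\Lambda^j}-C\lambda^j\qquad(j\ge k_0).\tag{8}$$

Let $\Lambda^k\le|z|<\Lambda^{k+1}$ with $k>k_0$. For $j\ge k+2$, all the ratios $|z/a|$ and $|z/p|$ are at most $2M\Lambda^{k+1-j}\le1/2$. So
$$\log|\Pi_j(z)|\ge-C\lambda^j\Lambda^{k+1-j}\qquad(j\ge k+2).\tag{9}$$
Sum (8) over $k_0\le j\le k+1$ and (9) over $j\ge k+2$. Among the non-negative terms in (8), keep only the one with $j=k-1$. This gives
$$\log|F(z)|\ge d_{k-1}\log\Lambda-C\lambda^k+\log|R(z)|,$$
where $C$ is still independent of $\Lambda$.

Since $d_{k-1}\ge c\lambda^k$, there is $\Lambda_0$ such that, for every $\Lambda\ge\Lambda_0$, the first two terms add up to at least $2\lambda^{k+1}$. For fixed $\Lambda$ the last term is $O(k)$. Therefore, for all large $z$ in the sector considered,
$$\log|F(z)|\ge\lambda^{k+1}\ge|z|^\sigma .$$
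In particular $m(r,F)\ge cr^\sigma$, so $T(r,F)\asymp r^\sigma$. The poles of $f$ have bounded multiplicities by (B2). This proves the Theorem, with $\ell=1$, for every order $\sigma\in(0,\log\lambda/\log\Lambda_0]$.

**Arbitrary order.** Given $\rho\in(0,\infty)$, choose $\ell$ so that $\sigma=\rho/\ell$ lies in this range. Let $f$ be the function just constructed, and put $\tilde f(z)=f(z^\ell)$. Then
$$\tilde f'(z)=\ell z^{\ell-1}f'(z^\ell),$$
so $\tilde f$ has all the properties stated in the Theorem. ∎
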